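# Bending, shears and spectral gap on compact character varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Σ be a closed surface of genus g ≥ 2 and G a compact connected Lie group. We prove that the mapping class group acts strongly ergodically on every component of the G-character variety. If G is semisimple, so does every non-central normal subgroup. The action of the mapping class group has a spectral gap for G = SU(2) in every genus, and for every G in large genus. We also prove Goldman's conjecture that the invariant measurable differential forms are generated by the symplectic forms.

## 1. Introduction

Let π be the fundamental group and Γ the mapping class group of a closed oriented surface Σ of genus g ≥ 2. Let G be a compact connected Lie group and M a connected component of Hom(π,G)/G. Each invariant symmetric bilinear form B on 𝔤 gives a Γ-invariant 2-form $\omega_B$ on the smooth part of M. We fix an invariant inner product, write ω for its symplectic form, and let μ be the Liouville probability measure.

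A probability-preserving action of a countable group is *strongly ergodic* if every sequence of sets with $\mu(\phi A_n\triangle A_n)\to0$ for all φ satisfies $\mu(A_n)(1-\mu(A_n))\to0$. It has a *spectral gap* if there is no almost invariant sequence of unit vectors of mean zero in $L^2$. Spectral gap implies strong ergodicity, which implies ergodicity.

### Previous results

* **Ergodicity.** The action of Γ on M is ergodic. Goldman [G97] proved this when the simple factors of G have rank one, and Pickrell and Xia [PX] proved it in general.
* **Normal subgroups.** Ergodicity is known for the Johnson kernel when G = SU(2) (Funar–Marché [FuM]), and for the Torelli group when G is semisimple and g ≥ 3 (Bouilly [Bo]). For an arbitrary non-central normal subgroup and G = SU(2), Marché and Wolff [MW] proved the weaker statement that almost every orbit is dense.
* **Spectral gap.** This is classical when G is a torus [Ro]. For two-dimensional relative character varieties, expansion and stationary measures are studied in [Ch, CDM]. DeWitt and Dolgopyat [DD] deduce an essential spectral gap from expansion of covectors on a closed manifold. Fisher [Fi] conjectured a spectral gap for Out(Fₙ), n > 3, and property (T) is now known for those groups. It is not known for Γ. I know of no previous proof of spectral gap, or of strong ergodicity, for a closed surface of genus at least two and a nonabelian G.
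* **Invariant tensors.** Goldman [G06, §2.1] conjectured that the forms $\omega_B$ generate the algebra of Γ-invariant measurable forms. He also recorded Andersen's conjecture that a differential operator commuting with Γ is a scalar.

### New results

**Theorem A.** For every G, every g ≥ 2 and every component M, the action of Γ on M is strongly ergodic. If G is semisimple, every non-central normal subgroup of Γ acts strongly ergodically and is weakly mixing.

Semisimplicity is needed, since the Torelli group acts trivially on Hom(π,U(1)).

**Theorem B.**

1. Suppose that each simple factor of G has rank one or has dimension less than g. Then the action of Γ on M has a spectral gap. This covers SU(2), SO(3) and U(2) for all g ≥ 2, and SU(n) for g ≥ n².
2. For a compact oriented surface with boundary and negative Euler characteristic, the mapping class group has a spectral gap on every relative SU(2)-character variety that contains no reducible representation.

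In genus zero, part 2 concerns the pure braid group acting on polygons in S³ with generic side lengths.

**Theorem C.** For every G, g ≥ 2 and M, each Γ-invariant measurable differential form on M equals almost everywhere a polynomial with constant coefficients in the forms $\omega_B$. If the centre of G has dimension at most one, every differential operator on the smooth part of M that commutes with Γ is a scalar.

A hypothesis on the centre is needed. For G = U(1)², the intersection pairing between the two factors defines an invariant second-order operator.

I do not prove spectral gap when a simple factor of rank at least two has dimension at least g. There, Theorem A is the strongest result obtained.

### Method

Howard, Manon and Millson [HMM], following Hurtubise and Jeffrey [HJ], cut a polygon along diagonals and attach frames to the cuts. Bending then becomes a torus action that rotates the frames, and the diagonal lengths are its moment map. They also regard polygons as representations into $G\ltimes\mathfrak g^*$.

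Bending along a curve on Σ gives a similar torus action. We treat one curve at a time, using only the open stratum where the torus acts smoothly. A Dehn twist rotates the frame by the value of the moment map. Its derivative is therefore a rotation composed with a *shear*. We show that these shears generate the symplectic Lie algebra and leave no measure on the projectivized tangent bundle invariant. Almost invariant functions would produce such a measure, either by oscillating or by concentrating at the singularities.

Invariant measures on projective spaces are a classical obstruction, going back to Furstenberg. Cantat and Dujardin [CD] use twists in a related way on complex surfaces.

## 2. Bending

### Standard facts

Let R ⊂ Hom(π,G) be the preimage of M. Let $R^*\subset R$ consist of the representations whose centralizer is the centre of G, and put $M^*=R^*/G$. We use the following facts; see [G84, Hu, Ra] and the summary in [FGLM].

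**(F1)** The components of Hom(π,G) are indexed by an obstruction class in π₁([G,G]). The set $M^*$ is open in M and is a nonempty connected analytic symplectic manifold of finite volume. Its tangent space at [ρ] is $H^1(\pi;\mathfrak g_\rho)$.

**(F2)** The product-of-commutators map $G^{2k}\to[G,G]$ is a submersion at each tuple whose centralizer in 𝔤 is the centre. The same holds for complex semisimple groups.

Let $a_1,b_1,\dots,a_g,b_g$ be standard generators of π. We will also need:

**(F3)** The distribution of $(\rho(a_1),\rho(b_1))$ is absolutely continuous on G².

Indeed, by (F2) the projection $R^*\to G^2$ is a submersion wherever the centralizer in 𝔤 of the remaining generators is the centre. Such points exist. Choose the remaining generators to generate a dense subgroup, and solve for the first two using Gotô's theorem that every element of the universal cover of [G,G] is a commutator. By analyticity and connectedness, such points have full measure.

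### Twists as bendings

A *curve* means an essential simple closed curve, oriented and based when necessary. Let σ: π → L be a homomorphism to any group, and let c ∈ L commute with σ(γ). To *bend* σ along γ by c, cut along γ and reglue by c. Explicitly:

* If γ is nonseparating, choose standard generators with $a_1=\gamma$, and replace $\sigma(b_1)$ by $\sigma(b_1)c$.
* If γ is separating, conjugate the restriction of σ to one side by c.

With a suitable convention of handedness, the Dehn twist $\tau_\gamma$ acts as bending by σ(γ).

For ρ: π → G and $\xi\in\mathfrak g^{\rho(\gamma)}$, let $X_{\gamma,\xi}$ be the cocycle tangent to bending by exp(sξ). It is Poincaré dual to the cycle γ⊗ξ [G86], so

$$\omega(X_{\gamma,\xi},u)=\pm\langle\xi,u(\gamma)\rangle\qquad\text{for all }u\in H^1(\pi;\mathfrak g_\rho).\tag{1}$$

The sign will play no role. Let $E_\gamma$ be the space of the classes $X_{\gamma,\xi}$. Its ω-orthogonal consists of the classes u whose restriction $u|_\gamma\in H^1(\langle\gamma\rangle;\mathfrak g_\rho)$ is zero.

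Let $\mathbb P\mathcal H$ be the Borel space of pairs (ρ,[u]), with $[u]\in\mathbb PH^1(\pi;\mathfrak g_\rho)$, modulo conjugation. Here ρ may be reducible. This space contains $\mathbb PTM^*$, and Γ acts on it.

**Lemma 1.** If a finite measure m on $\mathbb P\mathcal H$ is $\tau_\gamma$-invariant, then $u|_\gamma=0$ for m-almost every (ρ,[u]).

*Proof.* Norm cocycles by their values on the generators, and give cohomology the quotient norm. Put A = ρ(γ), and let ξ be the orthogonal projection of u(γ) to $\mathfrak g^A$. Then β = |ξ|/‖u‖ is a Borel function on $\mathbb P\mathcal H$, and it vanishes exactly when $u|_\gamma=0$. We show that β tends to zero along every forward orbit. Poincaré recurrence, applied to the sets {β > 1/n}, then proves the lemma.

Call a cocycle *normalized* if its value on γ lies in $\mathfrak g^A$. Any cocycle can be normalized by adding a coboundary, which increases its norm by at most a factor depending only on A and γ.

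Regard a normalized pair (ρ,u) as a representation into G⋉𝔤. It sends γ to (A,ξ), and $(A,\xi)^k=(A^k,0)(1,k\xi)$. Hence $\tau_\gamma^k(\rho,u)$ is obtained by bending $(\rho,u+kX_{\gamma,\xi})$ by $(A^k,0)$.

Bending by $(A^{\pm k},0)$ is linear on normalized cocycles, with norm bounded independently of k. It preserves normalized coboundaries, because these are the coboundaries of vectors fixed by A. Therefore

$$\|\tau_\gamma^ku\|\ge c\,\|u+kX_{\gamma,\xi}\|$$

with c > 0 independent of k. If ξ ≠ 0, then (1) gives $\omega(X_{\gamma,\xi},u)=\pm|\xi|^2\neq0$, so the right side tends to infinity. Since |ξ| is constant along the orbit, β tends to zero. ∎

### The torus action

Let T be a maximal torus with Weyl group W. Choose an open semialgebraic set 𝔄 ⊂ T whose W-translates are disjoint and have conull union. For example, take the set where p(t) > p(wt) for all w ≠ 1, for a polynomial p with trivial W-stabilizer. Each element of 𝔄 has centralizer T.

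For nonseparating γ, let $M_\gamma\subset M^*$ be the set of classes having a representative with ρ(γ) ∈ 𝔄. It is open, and conull by (F3). The representative is unique up to conjugation by T; choosing it amounts to framing the cut. Put $\theta_\gamma([\rho])=\rho(\gamma)$.

Bending defines a smooth action of T on $M_\gamma$. It preserves $\theta_\gamma$ and, by (1), the form ω. We have $\tau_\gamma x=\theta_\gamma(x)\cdot x$. Differentiating, with $t=\theta_\gamma(x)$, gives

$$D_x\tau_\gamma^k=(t^k)_*\,(1+kS_\gamma),\qquad S_\gamma v:=X_{\gamma,\,d\theta_\gamma(v)}.\tag{2}$$

The *shear* $S_\gamma$ is a T-invariant field of endomorphisms with $S_\gamma^2=0$. Its kernel is $\{u:u|_\gamma=0\}$. Write $v^2$ for the endomorphism ω(v,·)v. By (1),

$$S_\gamma=\pm\sum_jX_{\gamma,\xi_j}^2$$

for any orthonormal basis $(\xi_j)$ of $\mathfrak g^{\rho(\gamma)}$.

Call x *generic* if, for every nonseparating γ, it lies in $M_\gamma$ and $\theta_\gamma(x)$ generates a dense subgroup of T. By (F3), the generic points form a conull invariant set.

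**Lemma 2.** Let γ be nonseparating, and let E be a measurable $\tau_\gamma$-invariant field of subspaces of a tensor bundle over $M^*$. Then, almost everywhere, E is invariant under the bending torus and under $S_\gamma$, acting as a derivation. In particular, $S_\gamma$ annihilates every $\tau_\gamma$-invariant measurable tensor field.

*Proof.* For almost every x, the map $e(s)=s_*^{-1}E_{s\cdot x}$ satisfies

$$e(ts)=\exp(S_\gamma)\,e(s)$$

for almost every s ∈ T, by (2). The image of Haar measure under e is thus invariant under the unipotent map $\exp(S_\gamma)$.

Every orbit of a unipotent map on a Grassmannian converges to a fixed point, since its Plücker coordinates are polynomials in time. By recurrence, almost every e(s) is fixed. Hence e(ts) = e(s). Translation by t is ergodic, so e is essentially constant. This proves the first assertion. For the second, apply it to the line spanned by the tensor: a nilpotent operator annihilates any line it preserves. ∎

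For a polynomial class function h on G, the vector field

$$H_{h,\gamma}=X_{\gamma,\nabla h(\rho(\gamma))}$$

is analytic on all of $M^*$. On $M_\gamma$ these fields span $E_\gamma$, and their flows sweep out the T-orbits. This holds because W acts freely at points of 𝔄, so the gradients ∇h span 𝔱 there.

## 3. The Lie algebra generated by the shears

All curves in this section are nonseparating.

**Lemma 3.** Almost everywhere, $\sum_\gamma E_\gamma=TM^*$.

*Proof.* Let D be the span of all the fields $H_{h,\gamma}$. Let d be its maximal rank, attained on an open conull set U. By Lemma 2 and continuity, the generators of the γ-bending torus preserve D on $U\cap M_\gamma$. They are also sections of D, and each $H_{h,\gamma}$ is a combination of them with smooth coefficients. Thus D is involutive on U.

By ergodicity of Γ, there is a generic x ∈ U with dense Γ-orbit in $M^*$. Let O be the set of points reachable from x by the flows of the $H_{h,\gamma}$. By the Nagano–Sussmann theorem [Su], O is a connected immersed analytic submanifold, whose tangent spaces are spanned by the Lie algebra these fields generate. So dim O = d. At a generic point each twist is a bending, and nonseparating twists generate Γ. Hence O contains Γx.

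Choose $\gamma_1,\dots,\gamma_n$ with $\sum E_{\gamma_j}=D$ at x. Bend x successively along these curves by elements of a small semialgebraic neighbourhood of 1 ∈ T. The resulting set is semialgebraic, lies in the local leaf of D through x, and contains a neighbourhood of x in that leaf. It has dimension d.

A semialgebraic set has the same dimension as its Zariski closure. So if d < dim $M^*$, some G-invariant polynomial vanishes on this set but not identically on $M^*$. By analyticity it vanishes on O, and hence on the dense set Γx. This is a contradiction. ∎

Write $\mathfrak g=\mathfrak z\oplus\bigoplus_i\mathfrak g_i$, with 𝔷 the centre and each $\mathfrak g_i$ simple. Put $\mathfrak t_i=\mathfrak t\cap\mathfrak g_i$. There is an ω-orthogonal splitting

$$TM^*=(H\otimes\mathfrak z)\oplus\bigoplus_iV_i,\qquad H=H^1(\Sigma;\mathbb R),\quad V_i=H^1(\pi;\mathfrak g_i).$$

The shears preserve this splitting. Put $E_{\gamma,i}=E_\gamma\cap V_i$.

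For regular C ∈ G, let $P_C$ be the orthogonal projection onto the Cartan subalgebra $\mathfrak g^C$. It depends rationally on C. The quadratic form

$$q_C(\xi)=|\xi|^2-|P_C\xi|^2\qquad(\xi\in\mathfrak t)$$

belongs to $\mathcal Q=\bigoplus_i\mathrm{Sym}^2\mathfrak t_i^*$.

**Lemma 4.** For almost every B ∈ G, the forms $q_{Bt}$, with t ∈ T and Bt regular, span 𝒬.

*Proof.* Let n = dim 𝒬. The determinant of $q_{Bt_1},\dots,q_{Bt_n}$ is a rational function on G × Tⁿ, so it suffices to find one B that works.

Choose $Y\in\mathfrak t^\perp$ with a nonzero component $Y_\alpha$ in every root plane. For regular t ∈ T, the element exp(εY)t lies in $kTk^{-1}$, where

$$k=\exp\big(\varepsilon(1-\mathrm{Ad}_t)^{-1}Y+O(\varepsilon^2)\big).$$

Consequently

$$q_{\exp(\varepsilon Y)t}(\xi)=\varepsilon^2\sum_{\alpha>0}\frac{|Y_\alpha|^2}{|1-t^\alpha|^2}\,\alpha(\xi)^2+O(\varepsilon^3).$$

The functions $|1-t^\alpha|^{-2}$ are linearly independent, since each has a pole where the others are finite. As t varies, the leading terms therefore span the same space as the forms α².

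These forms span 𝒬. To see this, suppose a symmetric bilinear form b on $\mathfrak t_i^*$ satisfies b(α,α) = 0 for every root. The sum of the simple roots along any path in the Dynkin diagram is a root. Induction on the length of the path shows that b vanishes on every pair of simple roots, so b = 0.

Choose $t_1,\dots,t_n$ whose leading terms are independent, and then take ε small. ∎

**Proposition 5.** At almost every point, the Lie algebra 𝔏 generated by the shears is

$$\mathfrak L=(\mathfrak{sp}(H)\otimes1_{\mathfrak z})\oplus\bigoplus_i\mathfrak{sp}(V_i).$$

*Proof.* The shears lie in the right side, so we prove the reverse inclusion.

Take $\gamma=a_1$, A = ρ(a₁) ∈ 𝔄 and B = ρ(b₁). The curve $\delta=b_1a_1^k$ is simple and nonseparating. For $\xi\in\mathfrak t$ and $\eta\in\mathfrak g^{BA^k}$, formula (1) gives

$$\omega(X_{\delta,\eta},X_{\gamma,\xi})=\pm\langle\eta,\mathrm{Ad}_B\xi\rangle=\pm\langle\eta,\xi\rangle.\tag{3}$$

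Thus 𝔏 contains

$$[S_\gamma,[S_\gamma,S_\delta]]=-2S_\gamma S_\delta S_\gamma:\quad v\longmapsto\pm2X_{\gamma,\,P_AP_{BA^k}d\theta_\gamma(v)}.$$

It also contains $S_\gamma$. So it contains $v\mapsto X_{\gamma,Q\,d\theta_\gamma(v)}$ whenever Q is the symmetric operator of one of the forms $q_{BA^k}$. The powers of A are dense in T. By (F3) and Lemma 4, we may therefore take any Q ∈ 𝒬. Taking Q of rank one shows that the closed set

$$\mathcal C_i=\{v\in V_i:v^2\in\mathfrak L\}$$

contains $E_{\gamma,i}$. The same holds for every γ.

Next,

$$[v^2,w^2]=\omega(v,w)\big((v+w)^2-v^2-w^2\big).$$

If $\mathcal C_i$ contains two subspaces that are not ω-orthogonal, it therefore contains a dense subset of their sum, and hence the sum.

By (3) and (F3), $E_{\gamma,i}$ and $E_{\delta,i}$ are almost surely not orthogonal when γ and δ meet once. Indeed, $P_AP_B|_{\mathfrak t_i}$ is rational in B and is nonzero for regular B ∈ T. Any two nonseparating curves are joined by a chain in which consecutive curves meet once [FM, Chapter 4]. Hence $\mathcal C_i$ contains $\sum_\gamma E_{\gamma,i}$, which is $V_i$ by Lemma 3. The squares $v^2$ span $\mathfrak{sp}(V_i)$, so $\mathfrak{sp}(V_i)\subset\mathfrak L$.

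Subtracting these components from $S_\gamma$ leaves $\pm[\gamma]^2\otimes1_{\mathfrak z}$, where [γ] ∈ H is the Poincaré dual class. These elements span $\mathfrak{sp}(H)\otimes1_{\mathfrak z}$. ∎

### Proof of Theorem C

By Lemma 2, an invariant measurable form is annihilated by 𝔏 almost everywhere. By the first fundamental theorem of invariant theory for the symplectic group, the 𝔏-invariants of the exterior algebra are generated by the forms $\omega|_{V_i}$ and $\omega_H\otimes B$. Here $\omega_H$ is the intersection form and B is a symmetric form on 𝔷. These generators span the space of the forms $\omega_B$.

The tangent spaces, equipped with these forms, are all isomorphic. So a fixed list of monomials in the $\omega_B$ is a basis of the invariants at almost every point. The coefficients of an invariant form in this basis are invariant functions, and are constant by ergodicity.

The principal symbol of an invariant operator of order k is an invariant section of $\mathrm{Sym}^kTM^*$, so 𝔏 annihilates it. If dim 𝔷 ≤ 1, the tangent space is the sum of the standard representations of the factors of 𝔏. Its symmetric algebra then has no invariants of positive degree. Thus the operator is multiplication by an invariant function, which is constant. ∎

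## 4. Normal subgroups

We now strengthen Lemma 3: one orbit of curves under a normal subgroup already spans. The elements $\tau_\delta^k\tau_{\psi\delta}^{-k}$ used below also appear in [MW].

**Lemma 6.** Let γ and δ be nonseparating curves that are not isotopic as unoriented curves. For each i, the operators $S_\gamma$ and $S_\delta$ differ on $V_i$ over a set of positive measure.

*Proof.* The separating curves disjoint from δ fill the complement of δ. So one of them, ε, meets γ essentially. Write $\pi=F'*_{\langle\varepsilon\rangle}F''$. Up to conjugacy,

$$\gamma=w_1'w_1''\cdots w_n'w_n'',\qquad n\ge1,\quad w_j'\in F'\setminus\langle\varepsilon\rangle,\quad w_j''\in F''\setminus\langle\varepsilon\rangle.$$

Suppose the two operators agree on $V_i$ almost everywhere. A bending class along ε restricts trivially to δ. If it lies in $V_i$, it then restricts trivially to γ as well.

Let L be the complex adjoint group of $\mathfrak g_i$, and put f(ρ) = tr Ad ρ(γ) on Hom(π,L). We obtain the polynomial identities

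$$df\big(X_{\varepsilon,\nabla h(\rho(\varepsilon))}\big)=0$$

for all polynomial class functions h. They hold on an open set of smooth real points, and hence on an irreducible component of Hom(π,L). By Li's theorem [Li], the irreducible components are indexed by the obstruction class z ∈ π₁(L). So, for some z, the function f is invariant under bending along ε by the maximal torus $T_L$, at every ρ with obstruction z and with ρ(ε) generic in $T_L$. We construct a ρ for which this fails.

Let $\tilde L$ be the universal cover, with maximal torus $\tilde T$. Let κ be the Killing form, and let $e_\pm$ be highest and lowest root vectors with κ(e₊,e₋) = 1. Call $\rho':F'\to\tilde L$ *good* if $\rho'(\varepsilon)\in\tilde T$ and

$$\kappa(\rho'(w_j')e_+,e_+)\ne0\quad\text{for all }j.$$

Define good representations ρ″ of F″ in the same way, using $w_j''$ and e₋.

Take a Fuchsian representation π → SL₂(ℝ) in which ε is diagonal, and compose it with the principal homomorphism $SL_2\to\tilde L$. Both restrictions are good. Indeed, the coefficients in question are nonzero multiples of powers of off-diagonal matrix entries. These entries are nonzero because an element outside ⟨ε⟩ fixes neither endpoint of the axis of ε.

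Both restrictions have finite centralizer. By (F2), the values on ε of good representations of F′ contain a nonempty open subset of $\tilde T$. They form a constructible set, so they contain a Zariski open subset. The same is true for F″. We can therefore choose good ρ′ and ρ″ whose values on ε are generic and differ by any prescribed central element. They glue to a representation π → L with obstruction z.

Bend this representation by the element $s\in T_L$ on which every simple root takes the value y. If ℓ is the height of the highest root, then, as y → ∞,

$$\mathrm{Ad}\,s^{\pm1}=y^\ell\,\kappa(\cdot,e_\mp)\,e_\pm+O(y^{\ell-1}).$$

So f becomes a Laurent polynomial in y whose coefficient of $y^{2n\ell}$ is

$$\prod_j\kappa(\rho'(w_j')e_+,e_+)\,\kappa(\rho''(w_j'')e_-,e_-)\ne0.$$

Thus f is not constant under bending, a contradiction. ∎

**Proposition 7.** Let G be semisimple and N a non-central normal subgroup of Γ. For every nonseparating curve η,

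$$\sum_{\phi\in N}E_{\phi\eta}=TM^*\quad\text{almost everywhere.}$$

*Proof.* Fix i. Let $D_\eta\subset V_i$ be the span of the $V_i$-components of the fields $H_{h,\phi\eta}$, for φ ∈ N. It is N-invariant, and is an analytic subbundle over an open conull set. Almost everywhere it equals $\sum_\phi E_{\phi\eta,i}$, which is nonzero. Since N is normal, Γ permutes the $D_\eta$.

Let $\mathfrak l\subset\mathfrak{sp}(V_i)$ be the pointwise stabilizer of all the $D_\eta$. This is a measurable Γ-invariant field of subspaces, so its dimension is almost everywhere constant. By Lemma 2 and Proposition 5, it is an ideal in the simple algebra $\mathfrak{sp}(V_i)$. It suffices to show that 𝔩 ≠ 0, for then $\mathfrak l=\mathfrak{sp}(V_i)$ and so $D_\eta=V_i$.

Since N is not central, there are ψ ∈ N and a nonseparating curve δ such that γ = ψδ differs from δ as an unoriented curve. For every k,

$$\tau_\delta^k\tau_\gamma^{-k}=\tau_\delta^k\psi\tau_\delta^{-k}\psi^{-1}\in N.$$

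Hence $\tau_\delta^{-k}D_\eta=\tau_\gamma^{-k}D_\eta$.

Fix a generic point x near which $D_\eta$ is a subbundle, and an inner product on $T_xM^*$. Put $t=\theta_\delta(x)$ and $t'=\theta_\gamma(x)$. For s ∈ T near 1, let Π(s) be the orthogonal projection onto $s_*^{-1}(D_\eta)_{s\cdot x}$, using the δ-bending action. Define Π′(s′) likewise using the γ-bending action. Both are continuous. By (2),

$$(1-\Pi'(s'))\,(1+kS_\gamma)(1-kS_\delta)\,\Pi(s)=0$$

whenever $(s,s')=(t^k,t'^k)$ is near (1,1).

The left side has the form $C_0+kC_1+k^2C_2$, with each $C_j$ continuous in (s,s′). Let K be the closure of the group generated by (t,t′). Every point of K is a limit of powers $(t^k,t'^k)$ with k → ∞. Dividing by k² shows that $C_2$ vanishes on K near (1,1). Dividing by k then shows that $C_1$ vanishes there too.

At (1,1), the equation $C_1=0$ says that $S_\gamma-S_\delta$ preserves $D_\eta$. This holds for every η, so $(S_\gamma-S_\delta)|_{V_i}\in\mathfrak l$. By Lemma 6, 𝔩 ≠ 0. ∎

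## 5. Strong ergodicity

**Lemma 8.** Let N be a subgroup of Γ. Suppose that $f_n\to0$ weakly in $L^2(\mu)$ and that $\|f_n\circ\phi-f_n\|_2\to0$ for all φ ∈ N. Then there is a finite N-invariant measure on $\mathbb PTM^*$ whose projection to $M^*$ is the vague limit of $|f_n|^2\mu$ along a subsequence.

*Proof.* We use the theorem of Gérard and Tartar on microlocal defect measures [Gé, Ta]. Along a subsequence, there is a positive Radon measure m on the cosphere bundle such that

$$\langle Af_n,f_n\rangle\to\int\sigma_A\,dm.$$

This holds for every classical pseudodifferential operator A of order zero with compactly supported kernel, where $\sigma_A$ is the principal symbol.

Taking A to be a multiplication operator identifies the projection of m and shows that m is finite. Conjugating A by φ ∈ N does not change the limit, and it transforms the symbol by the cotangent lift of φ. So m is N-invariant. Finally, identify $T^*M^*$ with $TM^*$ using ω, and projectivize. ∎

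### Proof of Theorem A

Let N = Γ, or let G be semisimple and N non-central and normal.

*Step 1: a uniformly bounded, almost N-invariant sequence $(f_n)$ is precompact in $L^2$.*

Pass to a weakly convergent subsequence. Its limit is bounded and N-invariant. Subtracting it, we may assume that the limit is zero. Lemma 8 gives an N-invariant measure m whose projection is at most Cμ for some constant C.

Consider all N-invariant measures on $\mathbb PTM^*$ with the same mass as m and with projection at most Cμ. They form a nonempty convex set, which is weakly compact because it is tight and closed. Since N is normal, Γ preserves this set.

Fix a nonseparating curve η. By the Markov–Kakutani theorem, the set contains a $\tau_\eta$-invariant measure m′. This measure is also invariant under $\phi\tau_\eta\phi^{-1}=\tau_{\phi\eta}$ for all φ ∈ N. By Lemma 1, m′-almost every direction is ω-orthogonal to all the $E_{\phi\eta}$. These spaces span the tangent space μ-almost everywhere, by Lemma 3 or Proposition 7. Hence m′ = 0, and so m = 0.

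Thus $|f_n|^2\mu\to0$ vaguely on $M^*$ along a subsequence. Since the $f_n$ are uniformly bounded, $\|f_n\|_2\to0$ along it.

*Step 2: N is ergodic.*

The algebra of N-invariant sets is purely atomic. Otherwise its non-atomic part would carry an infinite orthogonal sequence of invariant ±1-valued functions, contradicting Step 1.

The group Γ permutes the atoms and preserves their measures, so each atom has a finite orbit. An atom is therefore invariant under a positive power of each nonseparating twist $\tau_\gamma$. At a generic point, every positive power of $\theta_\gamma$ generates a dense subgroup of T. So the atom is invariant under the bending torus, and hence under $\tau_\gamma$. It is thus Γ-invariant, and has full measure.

*Step 3: conclusion.*

If $(A_n)$ is an almost invariant sequence of sets, every subsequence of their indicator functions has an $L^2$-limit point, by Step 1. That limit is an invariant indicator function, so it is 0 or 1 by Step 2. This is strong ergodicity. Applying Step 2 to the component M × M for the group G × G gives weak mixing. ∎

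## 6. Spectral gap

Unbounded almost invariant functions could concentrate on a null set. We must therefore exclude *all* invariant measures on $\mathbb P\mathcal H$, including those over reducible representations.

**Proposition 9.** Under the hypothesis of Theorem B(1), there is no Γ-invariant probability measure on $\mathbb P\mathcal H$.

*Proof.* Suppose m is such a measure. By Lemma 1, almost every u restricts trivially to every curve. Its central component is then a homomorphism vanishing on the generators, so it is zero. We show that each component $u_i\in H^1(\pi;\mathfrak g_i)$ also vanishes almost everywhere, which contradicts u ≠ 0.

*Factors of rank one.* Let F be the free fundamental group of Σ minus a disc. Lift the action on $\mathfrak g_i\cong\mathfrak{su}(2)$ to $\tilde\rho:F\to SU(2)$.

If $\tilde\rho$ is irreducible, it is a smooth point of the SL₂(ℂ)-character variety of F, with tangent space $H^1(F;\mathfrak{sl}_2)$. Traces of simple closed curves generate the coordinate ring of this variety [GX]. Their derivatives along $u_i$ all vanish. Since $H^1(\pi;\mathfrak g_i)$ injects into this tangent space, $u_i=0$.

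If $\tilde\rho$ is reducible, then $\mathfrak g_i=\mathbb R\oplus\mathbb C_\chi$ for a unitary character χ. Trivial summands are handled like the centre, so assume χ ≠ 1. The $\mathbb C_\chi$-component of $u_i$ defines an isometric action of π on ℂ in which every simple loop has a fixed point.

Present Σ as a 4g-gon with opposite sides identified. The 2g loops through its centre generate π and pairwise cross once. The commutator of two of them is freely homotopic to a simple loop and has trivial linear part, so it acts trivially. The image of π is thus abelian. It contains a nontrivial rotation, whose centre is then a global fixed point. So again $u_i=0$.

*Factors of dimension d < g.* Here g ≥ 4. We combine Forni's variational formula [Fo] with a vector bundle estimate used by Landesman and Litt [LL]. Suppose that the invariant set $\{u_i\neq0\}$ has positive measure. Restrict m to it, and write u for $u_i$.

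For a point J of Teichmüller space, let K be the canonical bundle and 𝒱 the flat unitary bundle with fibre $\mathfrak g_i\otimes\mathbb C$. Write

$$u=\varphi+\bar\varphi,\qquad\varphi\in H^{1,0}=H^0(K\otimes\mathcal V),\qquad e_u(J)=\|\varphi\|^2.$$

Harmonic forms minimize energy, and a quasiconformal map changes energy by at most its dilatation. So the functions $\log e_u$ are uniformly Lipschitz in the Teichmüller metric.

Let $J_s$ be a holomorphic disc with Beltrami differential b at s = 0. In an orthonormal basis at s = 0, the space $H^{1,0}(J_s)$ is the graph of a holomorphic symmetric matrix Z = sB + O(s²). By the formula for the derivative of the period map (see [LL] for unitary coefficients), B is a nonzero constant multiple of the bilinear form

$$(\varphi,\psi)\longmapsto\int b\,\langle\varphi,\psi\rangle.$$

Here ⟨φ,ψ⟩ ∈ H⁰(K²) is the complex bilinear pairing.

Let x be the coordinate vector of φ at s = 0. The (1,0)-part of u at $J_s$ is (y,Zy), where $x=y+\bar Z\bar y$. Hence

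$$e_u(J_s)=|y|^2-|Zy|^2=|x|^2-2\operatorname{Re}(x^{\mathsf T}Zx)+2|Zx|^2+O(|Z|^3).$$

It follows that

$$\partial_s\partial_{\bar s}\log e_u\big|_{s=0}=\frac{2|Bx|^2}{|x|^2}-\frac{|x^{\mathsf T}Bx|^2}{|x|^4}\ \ge\ \frac{|Bx|^2}{|x|^2}.\tag{4}$$

Fix a base point $J_*$ and put

$$\Phi(J)=\int\log\frac{e_u(J)}{e_u(J_*)}\,dm.$$

This function is continuous and plurisubharmonic. Invariance of m gives $\Phi(\phi J)=\Phi(J)+\Phi(\phi J_*)$. So $\phi\mapsto\Phi(\phi J_*)$ is a homomorphism Γ → ℝ, and it vanishes because Γ has finite abelianization. Thus Φ descends to the moduli space of curves.

For g ≥ 3, two general points of that moduli space lie on a complete irreducible curve, since the Satake compactification has boundary of codimension two [HM]. By the maximum principle, Φ is constant.

Integrate Φ against the Laplacian of a nonnegative test function in a chart. By Fubini's theorem and (4), there are u and J at which the Levi form of $\log e_u$ vanishes. There Bx = 0 for every b. In other words,

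$$\langle\varphi,\psi\rangle=0\quad\text{for every }\psi\in H^0(K\otimes\mathcal V).$$

Since φ ≠ 0, all sections of K⊗𝒱 lie in a subbundle 𝒰 of rank d − 1.

The bundle K⊗𝒱 is semistable of slope 2g − 2, so the Harder–Narasimhan quotients of 𝒰 have slope at most 2g − 2. Those of negative slope have no sections. For the others, Clifford's theorem for semistable bundles [BGN, Theorem 2.1] gives

$$h^0\le\tfrac12\deg+\operatorname{rank}\le g\cdot\operatorname{rank}.$$

With Riemann–Roch, we obtain

$$d(g-1)\le h^0(K\otimes\mathcal V)=h^0(\mathcal U)\le g(d-1).$$

So g ≤ d, a contradiction. ∎

### Proof of Theorem B(1)

Suppose $(f_n)$ is an almost invariant sequence of unit vectors of mean zero. By ergodicity it tends weakly to zero. We construct a nonzero finite invariant measure on $\mathbb P\mathcal H$, contradicting Proposition 9.

Let $\hat\Gamma$ be the mapping class group of Σ minus a disc. It surjects onto Γ, and acts on the free group F fixing $r=\prod[a_j,b_j]$. It acts by diffeomorphisms on

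$$Y=\mathrm{Hom}(F,G)=G^{2g},$$

commuting with conjugation and preserving R.

Lift $|f_n|^2\mu$ to a G-invariant probability measure $\nu_n$ on $R^*$. Along a subsequence, $\nu_n$ converges to a $\hat\Gamma$-invariant probability measure ν on R. If $\nu(R^*)>0$, Lemma 8 gives the required measure.

Otherwise, ν gives positive mass to one of the finitely many orbit-type strata Z of the G-manifold Y, with stabilizer larger than the centre. The stratum Z is a $\hat\Gamma$-invariant submanifold of positive codimension. It is closed in the open set $Y'=Y\setminus(\bar Z\setminus Z)$, and $R^*\subset Y'\setminus Z$.

Let $p:\hat Y\to Y'$ be the real blow-up along Z. It is proper, the action of $\hat\Gamma$ lifts to it, and $p^{-1}(Z)$ is the projectivized normal bundle of Z. Lift the $\nu_n$ to $\hat Y$, and take a vague limit $\hat\nu$ along a subsequence. This limit is invariant, and $p_*\hat\nu=\nu|_{Y'}$ by properness. Its restriction to $p^{-1}(Z)$ is therefore a nonzero finite invariant measure. It is supported on limits of points of $R^*$.

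It remains to identify these limits with points of $\mathbb P\mathcal H$. For ρ ∈ Z with stabilizer C, put $\mathfrak m=(\mathfrak g^C)^\perp$. By the slice theorem,

$$T_\rho Y=Z^1(F;\mathfrak g),\qquad T_\rho Z=Z^1(F;\mathfrak g^C)+B^1(F;\mathfrak g).$$

The normal space is thus canonically $H^1(F;\mathfrak m)$. For ρ ∈ R, a class u in this space lies in $H^1(\pi;\mathfrak m)$ exactly when u(r) = 0.

Suppose that $\rho_j\in R^*$ converges in $\hat Y$ to (ρ,[u]). Using the bi-invariant metric, write $\rho_j=\exp_{\sigma_j}(u_j)$ with $\sigma_j\in Z$ and $u_j$ normal to Z. Let $C_j$ be the stabilizer of $\sigma_j$. The cocycle $u_j$ takes values in $(\mathfrak g^{C_j})^\perp$, and

$$1=\rho_j(r)=\exp\big(u_j(r)+O(|u_j|^2)\big)\,\sigma_j(r).$$

The element $\sigma_j(r)$ is near 1 and commutes with $C_j$, so its logarithm lies in $\mathfrak g^{C_j}$. Projecting to the orthogonal complement gives $u_j(r)=O(|u_j|^2)$. Dividing by $|u_j|$ and passing to the limit gives u(r) = 0.

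Hence $u\in H^1(\pi;\mathfrak m)\subset H^1(\pi;\mathfrak g)$. These identifications are equivariant, so we obtain the required measure on $\mathbb P\mathcal H$. ∎

### Proof of Theorem B(2)

A relative character variety without reducibles is a compact symplectic manifold, and the action on it is ergodic [G97, GX]. Formula (1) holds for the symplectic form on parabolic cohomology, so Lemmas 1 and 8 apply with the same proofs.

If there were no spectral gap, Lemma 8 would give an invariant probability measure on the projectivized tangent bundle. By Lemma 1, almost every direction would annihilate the differentials of the traces of all non-peripheral simple closed curves. The boundary traces are constant. These traces together generate the coordinate ring [GX], so their differentials span every cotangent space. This is a contradiction. ∎

**Remark.** Proposition 9 cannot hold for all G and all g. A cohomology class of a finite cover with finite mapping class group orbit gives an atomic invariant measure on $\mathbb P\mathcal H$ for a suitable unitary group. Such classes exist in genus two [Ma]. Removing the hypothesis of Theorem B(1) therefore needs a further argument.

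## References

[BGN] L. Brambila-Paz, I. Grzegorczyk, P. Newstead, *Geography of Brill–Noether loci for small slopes*, J. Algebraic Geom. 6 (1997).

[Bo] Y. Bouilly, *On the Torelli group action on compact character varieties*, preprint (2020).

[CD] S. Cantat, R. Dujardin, *Hyperbolicity for large automorphism groups of projective surfaces*, J. Éc. polytech. Math. 12 (2025).

[CDM] S. Cantat, C. Dupont, F. Martin-Baillon, *Dynamics on Markov surfaces: classification of stationary measures*, arXiv:2404.01721.

[Ch] P. N. Chung, *Stationary measures and orbit closures of uniformly expanding random dynamical systems on surfaces*, arXiv:2006.03166.

[DD] J. DeWitt, D. Dolgopyat, *Conservative coexpanding on average diffeomorphisms*, arXiv:2503.06855.

[FGLM] G. Forni, W. Goldman, S. Lawton, C. Matheus, *Infinitesimal random dynamics of certain Veech groups on SU(2)-character varieties*, arXiv:2605.11298.

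[Fi] D. Fisher, *Out(Fₙ) and the spectral gap conjecture*, arXiv:math/0601050.

[FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton, 2012.

[Fo] G. Forni, *Deviation of ergodic averages for area-preserving flows on surfaces of higher genus*, Ann. of Math. 155 (2002).

[FuM] L. Funar, J. Marché, *The first Johnson subgroups act ergodically on SU₂-character varieties*, arXiv:1206.2541.

[Gé] P. Gérard, *Microlocal defect measures*, Comm. Partial Differential Equations 16 (1991).

[G84] W. Goldman, *The symplectic nature of fundamental groups of surfaces*, Adv. Math. 54 (1984).

[G86] W. Goldman, *Invariant functions on Lie groups and Hamiltonian flows of surface group representations*, Invent. Math. 85 (1986).

[G97] W. Goldman, *Ergodic theory on moduli spaces*, Ann. of Math. 146 (1997).

[G06] W. Goldman, *Mapping class group dynamics on surface group representations*, arXiv:math/0509114.

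[GX] W. Goldman, E. Xia, *Ergodicity of mapping class group actions on SU(2)-character varieties*, arXiv:0901.1402.

[HJ] J. Hurtubise, L. Jeffrey, *Representations with weighted frames and framed parabolic bundles*, Canad. J. Math. 52 (2000).

[HM] J. Harris, I. Morrison, *Moduli of Curves*, Springer, 1998, Chapter 2.

[HMM] B. Howard, C. Manon, J. Millson, *The toric geometry of triangulated polygons in Euclidean space*, arXiv:0810.1352.

[Hu] J. Huebschmann, *Symplectic and Poisson structures of certain moduli spaces I*, Duke Math. J. 80 (1995).

[Li] J. Li, *The space of surface group representations*, Manuscripta Math. 78 (1993).

[LL] A. Landesman, D. Litt, *Canonical representations of surface groups*, Ann. of Math. 199 (2024).

[Ma] V. Marković, *Unramified correspondences and virtual properties of mapping class groups*, Bull. Lond. Math. Soc. 54 (2022).

[MW] J. Marché, M. Wolff, *Transitivity of normal subgroups of the mapping class groups on character varieties*, arXiv:2203.10946.

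[PX] D. Pickrell, E. Xia, *Ergodicity of mapping class group actions on representation varieties, I. Closed surfaces*, Comment. Math. Helv. 77 (2002).

[Ra] A. Ramanathan, *Moduli for principal bundles over algebraic curves I, II*, Proc. Indian Acad. Sci. Math. Sci. 106 (1996).

[Ro] J. Rosenblatt, *Uniqueness of invariant means for measure-preserving transformations*, Trans. Amer. Math. Soc. 265 (1981).

[Su] H. Sussmann, *Orbits of families of vector fields and integrability of distributions*, Trans. Amer. Math. Soc. 180 (1973).

[Ta] L. Tartar, *H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations*, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).
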